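\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}\newcommand{\M}{\mathbb M}\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}\renewcommand{\d}{\mathrm d}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cK}{\mathcal K}\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}\newcommand{\cS}{\mathcal S}\newcommand{\cI}{\mathcal I}
\newcommand{\sA}{\mathsf A}\newcommand{\sB}{\mathsf B}\newcommand{\sC}{\mathsf C}
\newcommand{\sm}{\mathsf m}\newcommand{\st}{\mathsf t}\newcommand{\bk}{\mathbf k}
\newcommand{\fg}{\mathfrak g}\newcommand{\CR}{\mathrm{CR}}\newcommand{\QD}{\mathrm{QD}}
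\newcommand{\ind}{\mathbf 1}

\title[SLE and a no-ghost formula]{SLE and a no-ghost formula\\ for string amplitudes in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We evaluate Polyakov's integral over the moduli space $\mathcal M_{g,n}$, in every genus and for $n\ge1$, for an arbitrary holomorphic top form with unitary monodromy. When it is finite, the integral equals a finite sum over cubic graphs whose edges carry only Virasoro primaries: the moduli, the descendants and the ghosts are integrated out exactly. The weights of the graphs are non-negative, independent of the form, and explicit. The proof rests on an SLE$_6$ version of McShane's identity, and on a factorisation of the Polyakov measure along conformal restriction hulls.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Baverez and Jego \cite{BJ25} identified the Jacobian of conformal welding with the determinant of the $bc$-ghost system. In string theory, this determinant turns a correlation function of central charge $26$ into a measure on moduli space, whose total mass is the string amplitude \cite{Pol81}. That mass is hard to compute. The bootstrap expands the integrand in Virasoro blocks, but these are tied to one pants decomposition, and they have no reason to be orthogonal on a fundamental domain. We replace the fundamental domain with a partition of unity built from SLE. The ghost determinant is precisely what makes the blocks orthogonal for this partition of unity. As a result, the amplitude is an explicit weighted sum of squared coefficients of primaries, in every genus.

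\subsection{Background}

Throughout, $n\ge1$ and $2g-2+n>0$. Integrals over moduli spaces are orbifold integrals, and $|\d z|^2$ is Lebesgue measure.

\textbf{Forms.} Give each puncture $z_i$ a non-zero tangent vector $a_i$. The Teichm\"uller space of such data is a bundle over $\mathcal T_{g,n}$ with fibre coordinates $\log a_i$. A \emph{form of weights} $\Delta_1,\dots,\Delta_n$ is a holomorphic section $\omega$, over this space, of the canonical bundle of $\mathcal T_{g,n}$, which is homogeneous of degree $\Delta_i-1$ in $a_i$. Its coefficients lie in a separable Hilbert space $H$. It is \emph{unitary} if it is equivariant for a unitary representation of the mapping class group on $H$.

Examples with $\Delta_i=1$ are the Koba--Nielsen forms with real exponents, the holomorphic top forms on finite covers of $\mathcal M_{g,n}$, and the square-integrable holomorphic top forms on $\mathcal T_{g,n}$ (take the regular representation). Through the Mumford isomorphism, Virasoro blocks of central charge $26$ are forms \cite{BS88}. If a correlation function is the squared norm of a vector of such blocks with unitary monodromy, then $\|\omega\|^2$ is Polyakov's integrand. For the unitary structure of Liouville blocks, see \cite{BGKRX}.

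\textbf{Primary coefficients.} Take a multicurve with $r$ components. Its Dehn twists commute, so $H=\int^\oplus H_\tau\,\rho(\d\tau)$, where they act on $H_\tau$ by the phases $e^{2\pi i\tau_e}$. The component of $\omega$ in $H_\tau$ has a unique expansion in Virasoro blocks with internal weights $h\in\tau+\Z^r$ (Lemma \ref{L:primary}). The coefficient $\omega_h$ is a unitary form on the cut surface, with weight $h_e$ at the two new punctures of the curve $e$. It is computed from finitely many terms of the $q$-expansion of $\omega$. We write
\[
\int\d h\quad\text{for}\quad\int\rho(\d\tau)\sum_{h\in\tau+\Z^r}.
\]
Three-punctured spheres are identified with $\hat\C\setminus\{0,1,\infty\}$, with the standard tangent vectors. For a pants decomposition $\Gamma$, the coefficient is then a vector $c_\Gamma(h)\in H_\tau$. In a conformal field theory, $\|c_\Gamma(h)\|^2$ is a product of structure constants, summed over the spinless primaries of weights $h$.

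\textbf{Werner's measure and amplitudes.} Let $\nu$ be Werner's measure \cite{Wer08}, that is, the SLE$_{8/3}$ loop measure. It is defined on every Riemann surface and is preserved by conformal embeddings. We write $\CR$ for the conformal radius seen from a puncture, with the tangent vector as unit. We normalise $\nu$ so that the loops around $0\in\C$ with $0<\log\CR<1$ have mass one. The \emph{amplitude} of a unitary form with weights $\Delta_i\ge1$ is
\begin{equation}\label{E:amplitude}
\cZ(\omega)=\int_{\mathcal M_{g,n}}\|\omega\|^2\int\prod_{i:\,\Delta_i>1}\CR(\eta_i)^{2\Delta_i-2}\,\nu(\d\eta_i).
\end{equation}
Here the loops are disjoint, and $\eta_i$ bounds a disc whose only puncture is $z_i$. When all $\Delta_i=1$ there are no loops, and $\cZ(\omega)=\int\|\omega\|^2$ is Polyakov's integral.

We parametrise weights by $h=(25-4p^2)/24$, with $p\in[0,\frac12]\cup i\R_+$. Two moments of loops around $0$ are known for $h>1$ \cite{ARS22,ACSWa}:
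\begin{equation}\label{E:tm}
\begin{aligned}
\st(h)&:=\int_{0<\log\CR_0<1}(\CR_0\,\CR_\infty)^{2h-2}\,\d\nu=\frac{\sqrt3\,p}{\sin(2\pi p/3)},\\
\sm(h)&:=\int_{\eta\subset\D}\CR_0^{2h-2}\,\d\nu=\frac{3\pi}{\cos\pi p}.
\end{aligned}
\end{equation}

\subsection{The no-ghost formula}\label{SS:main}

We define three positive functions on $[1,\infty)^3$ from the sphere with punctures $(z_1,z_2,z_3)=(0,1,\infty)$. Loops $\eta_i$ are weighted by $\CR^{2h_i-2}\nu$, and are absent when $h_i=1$. The \emph{exploration} is an SLE$_6$ aimed at $z_3$. It starts from a point of $\eta_1$ sampled from harmonic measure seen from $z_1$, or from $z_1$ itself if $h_1=1$. When it stops, $D_i$ denotes the component of $z_i$ in the complement of the curve and the loops.
\begin{itemize}[leftmargin=*]
\item $\sA(h_1,h_2,h_3)$ is the mass of disjoint triples $(\eta_1,\eta_2,\eta_3)$.
\item $\sB(h_1,h_2;h_3)$ is the integral of $\CR(D_3)^{2h_3-2}$ over disjoint pairs $(\eta_1,\eta_2)$ and the exploration, stopped when it hits $\eta_2$ or separates $z_2$ from $z_3$.
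\item $\sC(h_1;h_2,h_3)$ is the integral of $\CR(D_2)^{2h_2-2}\CR(D_3)^{2h_3-2}$ over $\eta_1$ and the exploration, stopped when it separates $z_2$ from $z_3$.
\end{itemize}
All three are finite, since the conformal radii are bounded.

\begin{theorem}\label{T:main}
Let $\omega$ be a unitary form with weights $\Delta_i\ge1$ and $\cZ(\omega)<\infty$. Then only internal weights greater than $1$ occur. If $(g,n)\ne(0,3),(1,1)$, we have
\begin{equation}\label{E:recursion}
\begin{aligned}
\cZ(\omega)={}&2\pi\sum_{j=2}^n\int\frac{\sB(\Delta_1,\Delta_j;h)}{\st(h)}\,\cZ(\omega^j_h)\,\d h\\
&+\frac{(2\pi)^2}2\sum_\Pi\int\frac{\sC(\Delta_1;h,h')}{\st(h)\st(h')}\,\cZ(\omega^\Pi_{h,h'})\,\d(h,h').
\end{aligned}
\end{equation}
Here $\omega^j_h$ is the coefficient along a curve enclosing $z_1$ and $z_j$. The second sum runs over the mapping class group orbits of pairs of pants $\Pi$ bounded by $z_1$ and two ordered non-peripheral curves, and $\omega^\Pi_{h,h'}$ is the coefficient along these curves. In the two remaining cases,
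\begin{align}
(0,3):\quad&\cZ(\omega)=\sA(\Delta_1,\Delta_2,\Delta_3)\,\|\omega\|^2,\notag\\
(1,1):\quad&\cZ(\omega)=\pi\int\frac{\sC(\Delta_1;h,h)\,\sm(h)}{\st(h)}\,\|\omega_h\|^2\,\d h.\label{E:torus}
\end{align}
\end{theorem}

\begin{corollary}\label{C:graphs}
There are functions $W_\Gamma\ge0$, indexed by the connected cubic graphs of genus $g$ with $n$ labelled legs, such that for every $\omega$ as in Theorem \ref{T:main},
\[
\cZ(\omega)=\sum_\Gamma\int W_\Gamma(\Delta;h)\,\|c_\Gamma(h)\|^2\,\d h.
\]
Each $W_\Gamma$ is a finite sum of products of $\sA,\sB,\sC,\sm$ and $1/\st$, and does not depend on $\omega$ or $H$.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{C:graphs}, assuming Theorem \ref{T:main}]
The amplitudes on the right of \eqref{E:recursion} are finite for almost all weights, so we may iterate. A form on a disconnected surface is treated as a form on one component, with values in the Hilbert space of forms of finite amplitude on the others. By Lemma \ref{L:primary}, extracting coefficients in stages produces $c_\Gamma(h)$.
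\end{proof}

The shape of \eqref{E:recursion} is that of Mirzakhani's recursion \cite{Mir07}, which rests on McShane's identity \cite{McS98}. Ishibashi \cite{Ish22} and F{\i}rat and Valdes-Meller \cite{FV24} applied the hyperbolic identity to string amplitudes. Their recursions sum over matter and ghost states of all levels, and still integrate over hyperbolic lengths. In complex dimension one, modular integrals can also be converted into sums by the methods of Rankin--Selberg and Rademacher; see \cite{BCEHM}. We know of no earlier formula in terms of primaries alone that holds in every genus.

Theorem \ref{T:main} needs no convergence result for Virasoro blocks. It does not cover surfaces without punctures, or amplitudes that diverge because of a tachyon. It is related to Verlinde's conjecture \cite{Ver90,CEZ23}, which predicts that blocks are orthogonal for a different weight, the timelike Liouville partition function. We do not prove that conjecture.

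The main step of the proof is Theorem \ref{T:factor}, which factorises the Polyakov measure along a conformal restriction hull. It carries the divergence computation of \cite{BJ25} over to surfaces with moduli, within the framework proposed by Kontsevich and Suhov \cite{KS07}. For one loop on the sphere, the relation between SLE and the Virasoro algebra that we use goes back to \cite{CP14,BJ24,BJ25}. It was recently applied to conformal loop ensembles in \cite{JSW26,CLE26}.

\subsection{The vertices}

Let $b=\sqrt{2/3}$ and $Q=b+1/b$, and let $\Upsilon=\Upsilon_b$ be the special function in the DOZZ formula \cite{KRV20}. Set
\[
R=R_0\prod_{i=1}^3\frac{b^{-p_i/3}\,\Gamma(1-\frac23p_i)}{\Gamma(p_i)\,\Upsilon(bp_i)}\ \prod_{\pm,\pm}\Upsilon\Big(\frac Q2+\frac b2(p_1\pm p_2\pm p_3)\Big),
\]
where the constant $R_0$ makes $R=1$ at $h_1=h_2=h_3=1$. Up to one factor per leg, this is the imaginary DOZZ constant. Define
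\[
k_p(\cosh s)=\frac{\pi\sinh ps}{\sin\pi p\,\sinh s},\qquad
k_{p,p'}(\lambda)=\int_0^\infty\frac{k_p(\cosh t)\cosh p't}{\lambda+\cosh t}\,\d t.
\]
Finally, let $\cI_1[k]=\frac3{\pi^2}k(\frac12)$ and, for $h>1$,
\[
\cI_h[k]=\frac9{\pi^2p}\int_0^\infty\big(k(\tfrac12)-k(\cosh s)\big)\frac{\sinh ps\,\sinh s}{\cosh(3s/2)}\,\d s.
\]

\begin{theorem}\label{T:vertices}
For $h_1,h_2,h_3\ge1$,
\[
\sA=R\prod_{i:\,h_i>1}\sm(h_i),\qquad \sC=R\,\cI_{h_1}[k_{p_2}k_{p_3}].
\]
Moreover, $\sB=\sC$ if $h_2=1$, and $\sB=\sm(h_2)\,\sC+3\pi R\,\cI_{h_1}[k_{p_2,p_3}]$ if $h_2>1$.
\end{theorem}

The proof follows the method of Ang, Cai, Sun and Wu \cite{ACSWb}, who obtain moments of conformal radii from conformal welding and the DOZZ formula. Appendix \ref{A:checks} tests both theorems on two classical integrals.

\subsection{Notations}

\noindent $X$, $K$, $\Sigma=X\setminus K$: a surface, a hull and its face.

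\noindent $S$, $Y$: the hull and the face, capped with discs; $f_e$, $g_e$: the charts of the caps.

\noindent $\cK$: the ghost line; $L_v$, $L_n$: the action of vector fields on its sections.

\noindent $\bk$: an integer partition for each cut curve; $G_h(\bk,\bk')$: the product of the Gram matrices of the Verma modules of weights $h_e$ at $c=26$. It is positive definite when all $h_e>0$.

\section{Setup and preliminary results}

Until Section \ref{S:vertices}, the moduli of a surface include the tangent vectors at its punctures, and a form is regarded as a top form in all the moduli by wedging with the $\d a_i/a_i$. Punctures of weight $1$ carry no tangent vector. In exchange, we replace $\CR^{2\Delta-2}\nu$ by
\[
\nu_\Delta=\tfrac1{2\pi}\ind_{\{0<\log\CR<1\}}\CR^{2\Delta-2}\,\nu.
\]
By homogeneity, this leaves \eqref{E:amplitude} unchanged.

\subsection{The ghost line}

Let $X$ be a compact surface with punctures, possibly disconnected, and let $\Theta$ be the sheaf of holomorphic vector fields vanishing at the punctures. The \emph{ghost line} is $\cK(X)=\det H^0(\Theta)\otimes\det H^1(\Theta)^*$. If $X$, with its tangent vectors, has no infinitesimal automorphisms, this is the canonical line of its Teichm\"uller space.

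A holomorphic vector field $v$ near an analytic circle defines a deformation $\hat v$, obtained by cutting along the circle and regluing with the flow of $v$. We choose the sign so that $v\mapsto\hat v$ preserves brackets. Suppose that the circle bounds an unpunctured disc with chart $z$. The fields near the circle split as $\fg_+\oplus\fg_-$, with projections $\pi_\pm$. Here $\fg_+$ consists of the fields regular in the disc, and $\fg_-$ is spanned by $v_n=z^{-n}\partial_z$, $n\ge1$. Elements of $\fg_+$ only change the chart. If $x$ is a local coordinate on Teichm\"uller space and $z_x$ is a holomorphic family of charts on the surfaces $X_x$, we can write
\[
\hat v=s(v)+\widehat{w(v)},
\]
where $s(v)$ is a vector field in $x$ and $w(v)\in\fg_+$.

We also need sewing. If a surface $Y$ has charts $f_e,g_e$ centred at $r$ pairs of punctures, the identifications $f_e(z)\sim g_e(1/z)$ produce a surface $X$. The following properties of the determinant line are standard \cite{Seg04,BS88,ADKP}.

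\begin{proposition}\label{P:line}
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item Regluing along a circle with a chart lifts canonically to an operator $L_v$ on sections of $\cK$. In the situation above, it is the regularised Lie derivative
\begin{equation}\label{E:Lie}
L_v\omega=\mathrm{Lie}_{s(v)}\,\omega-\mathrm{Tr}_{\fg_-}(\pi_-\circ\mathrm{ad}_v\circ w)\,\omega.
\end{equation}
Around a puncture, the lifts $L_n$ of $-z^{n+1}\partial_z$ satisfy the Virasoro relations with $c=26$. The primary sections of weight $h$ are the forms of weight $h$.
\item If two collections of regluings give the same first order deformation of a subsurface relative to its boundary, their lifts differ by a scalar which does not depend on the rest of $X$.
\item Sewing induces holomorphic and associative isomorphisms $\cK(Y)\to\cK(X)$, written $\sigma\mapsto\sigma^\#$. Away from the sewing discs, they commute with regluing and with adding punctures. The pullback $F$ of a section of $\cK(X)$ satisfies the Ward identity
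\begin{equation}\label{E:Ward}
L_n^{f_e}F=L_{-n}^{g_e}F,\qquad n\in\Z.
\end{equation}
\item Let $Y$ stay in a compact set, and let $f_e,g_e$ extend to discs whose radii have product tending to infinity. Then $X$ has plumbing coordinates $(Y',q)$ with $Y'-Y\to0$ and $q_e\sim f_e'(0)g_e'(0)$. Moreover, $\sigma^\#\sim\pm\,\sigma\wedge\bigwedge_e\d q_e/q_e$.
\end{enumerate}
\end{proposition}

The trace term in \eqref{E:Lie} is the divergence of $\hat v$ along the space of charts, after removal of the operator $\pi_+\mathrm{ad}_v\pi_+$, which does not depend on $X$. As a check on signs, it gives the anomaly $1\cdot5+2\cdot4=13=c/2$ in $[L_2,L_{-2}]$.

\subsection{Primary coefficients}

\begin{lemma}\label{L:primary}
Let $\omega$ be a form on which the twists along a multicurve act by $e^{2\pi i\tau_e}$. Suppose that, relative to $\bigwedge\d q_e/q_e$, its expansion has only positive exponents in each $q_e$. There are unique forms $\omega_h$ on the cut surface, with $h\in\tau+\Z^r$ and $h_e>1$, such that
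\begin{equation}\label{E:expansion}
F=\sum_h\sum_{\bk,\bk'}G_h^{-1}(\bk,\bk')\,L^f_{-\bk}L^g_{-\bk'}\,\omega_h.
\end{equation}
This holds separately in each degree of homogeneity under dilations of the $f_e$, where the sum is finite. The coefficients may be extracted one curve at a time.
\end{lemma}

\begin{proof}
Write $F(f(\lambda\,\cdot),g)=\sum_N\lambda^{N-1}F_N(f,g)$, with $N\in\tau+\Z^r$ and $N_e>1$. By homogeneity, $F_N$ is defined for all germs of charts, and it has weight $N$ in both $f$ and $g$. Take a non-zero term with $\sum N_e$ minimal. By \eqref{E:Ward}, it is killed by all $L_n^{f_e}$ and $L_n^{g_e}$ with $n>0$, so it is a form $\omega_N$. The inner sum of \eqref{E:expansion} built from $\omega_N$ also satisfies \eqref{E:Ward}, because $L_n$ and $L_{-n}$ are adjoint for $G_N$. Subtract it and repeat. This proves existence and uniqueness. The last claim follows from uniqueness and Proposition \ref{P:line}(iii).
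\end{proof}

The loop integral in \eqref{E:amplitude} is bounded below near each nodal surface. So if $\cZ(\omega)<\infty$, almost every spectral component of $\omega$ is locally square-integrable there, and Lemma \ref{L:primary} applies to it. By uniqueness, each $\omega_h$ is unitary.

\subsection{Hulls and a McShane identity}

A \emph{type} $\Pi$ is either a pair of pants, one or two of whose ends are punctures, or a disjoint union of once-punctured discs. We denote by $r$ its number of boundary circles. Fix an isotopy class of $\pi_1$-injective embeddings of $\Pi$ in $X$, sending punctures to punctures. A \emph{hull} $K$ is a decreasing intersection of closed copies of $\Pi$ in this class, with the punctures filled in, such that no component of $K$ is a point. Its \emph{face} is $\Sigma=X\setminus K$. Let $\cE$ be the space of pairs $(X,K)$, with $X$ in Teichm\"uller space. It is locally compact for the Carath\'eodory topology on $\Sigma\subset X$.

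A family of measures $\P_X$ on hulls, with locally bounded mass, is \emph{local} if it has the restriction property: for every open copy $U$ of $\Pi$, the restriction of $\P_X$ to $\{K\subset U\}$ depends only on the Riemann surface $U$ and its tangent vectors. For example, a product of measures $\nu_h$, restricted to disjoint loops, defines a local measure on unions of discs.

\begin{lemma}\label{L:McShane}
Let $(g,n)\ne(0,3)$. There are local measures $\P^\Pi$ such that
\begin{equation}\label{E:McShane}
\int\prod_{i:\,\Delta_i>1}\nu_{\Delta_i}(\d\eta_i)=\sum_\Pi\int\Psi_0(\Sigma)\,\P^\Pi_X(\d K).
\end{equation}
The sum is over isotopy classes of pants containing $z_1$ with non-peripheral boundary, and $\Psi_0(\Sigma)$ is the mass of disjoint loops in $\Sigma$ around its punctures. On the three-punctured sphere, $\P^\Pi$ is given by the exploration defining $\sB$ if $r=1$, and $\sC$ if $r=2$.
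\end{lemma}

\begin{proof}
Fix the loops. The cover of $X$ associated with $z_1$ is $\D\setminus\{0\}$. Lift $\eta_1$, and run SLE$_6$ from it towards $\infty$ as in Section \ref{SS:main}. Let $K_t$ be the filled hull. Stop at the first time $T$ when $K_t$ fails to project injectively to $X$, or its projection meets another loop.

This happens before the curve reaches $\partial\D$. Indeed, $X$ has finite hyperbolic area, whereas we claim that the hull at the exit time has infinite area. For whole-plane SLE$_6$, this hull has the law of a stopped Brownian hull \cite[Theorem 9.1]{LSW03}, and Brownian motion surrounds infinitely many disjoint hyperbolic balls of a fixed radius. For a start from $\eta_1$, recall that the law of SLE$_6$ in an annulus, until it hits the other boundary, is conformally invariant \cite{LSW01,Zha04}. We may therefore compare with whole-plane SLE$_6$ after the time when its complement in $\D$ has the right modulus. The comparison map extends analytically across $\partial\D$, so the claim follows.

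If the curve stops on $\eta_j$, its hull and the disc of $\eta_j$ meet at one point. Their union $K$ is a hull containing $z_1$ and $z_j$, with $r=1$.

Otherwise, injectivity already fails on the union of the curve and the disc of $\eta_1$. If it did not, a Jordan curve closely surrounding $K_T$ would project to a simple peripheral curve, and its whole interior would embed. So the tip is a new point at time $T$, and the projection identifies it with exactly one other point of $K_T$. The image of $K_T$ is then a decreasing intersection of annuli containing $z_1$. Neither boundary curve is contractible, since otherwise $K_T$ would embed. If one of them bounds a disc with a single puncture $z_j$, we add this disc to the image and get a hull with $r=1$. If not, the image is a hull with $r=2$.

Let $\P^\Pi_X$ be the law of $K$ on the event that its class is $\Pi$, where only the loops around punctures of $\Pi$ are used, and are integrated against the $\nu_{\Delta_i}$. It is local by the conformal invariance just recalled and the restriction property of $\nu$. The other loops leave the outcome unchanged exactly when they lie in $\Sigma$. Fubini's theorem gives \eqref{E:McShane}.
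\end{proof}

\section{Factorisation of the Polyakov measure}

In this section, $\P$ is a local measure, $\omega$ is a nowhere vanishing scalar holomorphic top form, and $\M=|\omega|^2(\d X)\,\P_X(\d K)$. Let $\cB$ be the Teichm\"uller space of faces, with their tangent vectors. We assume that faces have no infinitesimal automorphisms.

\subsection{Integration by parts}

Let $\mu(\Sigma)$ be a smooth Beltrami differential, compactly supported in the punctured surface $\Sigma$ and depending smoothly on $\Sigma\in\cB$. Deform $(X,K)$ by $t\mu(\Sigma)$, and let $V$ be the complex derivative $\partial_t$ at $t=0$. To lift $V$ to $\cK$, split $\mu$ into pieces supported in small discs, with charts depending smoothly on $\Sigma$. Each piece is equivalent to regluing by its Cauchy transform. Let $L_\mu$ be the sum of the corresponding lifts.

A \emph{test function} is a compactly supported continuous function on $\cE$ which is continuously differentiable under deformations supported in the face. By the Ahlfors--Bers theorem, this differentiability holds for the moduli of $X$ and $\Sigma$, and for the Taylor coefficients of the embedding $\Sigma\to X$ and of the charts $f_e$ below. In particular, there are partitions of unity made of test functions.

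\begin{lemma}\label{L:ibp}
There is a smooth function $J$ on $\cB$, independent of $\Pi$, $\P$ and $\omega$, such that for all test functions $\Phi$,
\[
\int V\Phi\,\d\M=-\int\Phi\,\Big(\frac{L_\mu\omega}{\omega}+J(\Sigma)\Big)\,\d\M.
\]
\end{lemma}

\begin{proof}
The claim is linear in $\mu$ and local on $\cE$. We may thus assume that there is a holomorphic family of charts $z_x$ whose closed discs lie in the face and contain the support of $\mu$ in their interior. For a fixed field $v$, let $D_v$ be the complex derivative on $\cE$ given by regluing along the boundary of this disc. Regluing is conformal near $K$, so by locality it carries $\P_{X_x}$ to the measure of the new surface. Meanwhile $x$ moves along $s(v)$. Therefore
\begin{equation}\label{E:fixed}
\int D_v\Phi\,\d\M=-\int\Phi\,\frac{\mathrm{Lie}_{s(v)}\,\omega}{\omega}\,\d\M.
\end{equation}

Now let $v=\sum_nb_nv_n$ be the field equivalent to $\mu(\Sigma)$, so that $V=\sum_nb_nD_{v_n}$. The $b_n$ are smooth functions of the pair $(\Sigma,z)$. They decay geometrically, together with their derivatives, because $\mu$ is supported in a smaller disc. Apply \eqref{E:fixed} to $v_n$ and $b_n\Phi$, and sum over $n$. The divergence of $V$ is found to be
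\[
\sum_nb_n\frac{\mathrm{Lie}_{s(v_n)}\,\omega}{\omega}+\sum_nD_{v_n}b_n.
\]
On functions of $(\Sigma,z)$, we have $D_{v_n}=\hat v_n-\widehat{w(v_n)}$. The sum $J(\Sigma,z)=\sum_n\hat v_nb_n$ involves only the face and the chart. A change of chart by $w\in\fg_+$ leaves $\mu$ unchanged, so it changes $v$ by $\pi_-[v,w]$. Hence
\[
\sum_n\widehat{w(v_n)}\,b_n=\mathrm{Tr}_{\fg_-}(\pi_-\circ\mathrm{ad}_v\circ w).
\]
By \eqref{E:Lie}, the divergence equals $L_v\omega/\omega+J(\Sigma,z)$. This expression is continuous, so on the support of $\M$ it does not depend on the family $z_x$. At each point, we evaluate it with a family passing through the chart attached to $\Sigma$.
\end{proof}

\subsection{Separating the hull from the face}

Suppose now that every component of the face has negative Euler characteristic. Give $\Sigma$ its hyperbolic metric with geodesic boundary, and glue in discs at constant speed. We obtain a surface $Y$ with charts $g_e$ such that $\Sigma=Y\setminus\bigcup g_e(\overline\D)$, and these charts extend beyond $\overline\D$. Fix holomorphic trivialisations of the tangent lines at the new punctures, and rotate the charts so that $g_e'(0)>0$. Fix also a nowhere vanishing holomorphic section $\omega_Y$ of $\cK(Y)$.

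Let $S$ be obtained from $\Pi$ by closing each boundary circle with a punctured disc. It is a three-punctured sphere or a union of twice-punctured spheres, and $\cK(S)$ has a standard generator $\omega_S$. The new punctures of $S$ and $Y$ carry no tangent vectors. Let $\cS$ be the space of pairs $(S,f)$, where the $f_e:\D\to S$ are univalent, are centred at the new punctures, and have disjoint images avoiding the other punctures. The angles $\theta_e=\arg f_e'(0)$ are lifted to $\R$. With $K=S\setminus\bigcup f_e(\D)$, define on $\cS$ the measure
\[
\Q=|\omega_S|^2(\d S)\,\P_S(\d K)\prod_e\d\theta_e.
\]

Sewing $f_e(z)\sim g_e(1/z)$, for $|z|$ slightly less than $1$, gives a homeomorphism $\cS\times\cB\to\cE$. Its inverse caps a neighbourhood of $K$ using the collars of $\Sigma$, so no regularity of $K$ is needed. Define the function $F$ by $\omega=F\cdot(\omega_S\otimes\omega_Y)^\#$.

\begin{theorem}\label{T:factor}
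There is a measure $\varrho$ on $\cB$, independent of $\Pi$, $\P$ and $\omega$, such that
\[
|\omega|^2(\d X)\,\P_X(\d K)=|F|^2\;\Q\otimes\varrho.
\]
\end{theorem}

Dividing by a fixed scalar form shows that the same identity holds for any $H$-valued form, with norms in place of absolute values.

\begin{proof}
Let $\M_0=|F|^{-2}\M$, which does not depend on $\omega$.

\emph{Step 1: $\M_0$ is a product.} Let $\xi$ be a real vector field on $\cB$. Trivialise the family of faces by diffeomorphisms which are the identity in the charts $g_e$ near the boundary, and in charts near the punctures. Then $\xi$ is represented by a differential $\mu(\Sigma)$ as above. The real deformation $V+\bar V$ fixes $(S,f)$ and moves $\Sigma$ along $\xi$. By Proposition \ref{P:line}(iii),
\[
2\,\mathrm{Re}\frac{L_\mu\omega}{\omega}=\xi\log|F|^2+2\,\mathrm{Re}\frac{L_\mu\omega_Y}{\omega_Y},
\]
and the last term is a function of $\Sigma$. Lemma \ref{L:ibp} thus gives
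\[
\int\xi\Phi\,\d\M_0=-\int\Phi\,j_\xi(\Sigma)\,\d\M_0,
\]
where $j_\xi$ is smooth and independent of $\Pi$ and $\P$.

Take $\Phi=\phi(S,f)\chi(\Sigma)$ with $\phi\ge0$. The marginal of $\phi\,\M_0$ on $\cB$ is a weak solution of a linear system which prescribes its logarithmic gradient. It is therefore zero or has a smooth positive density. Since $\cB$ is connected, all these marginals, for all $\phi$, $\Pi$ and $\P$, are multiples of one measure $\varrho$. Hence $\M_0=\Q'\otimes\varrho$ for some measure $\Q'$ on $\cS$.

\emph{Step 2: identification of $\Q'$.} Let $\chi(Y,y)\ge0$ be non-zero, continuous and compactly supported, with $y\in\R^r$. Put $\chi_L(\Sigma)=\chi(Y,L+\log g'(0))$, and let $L\to\infty$. On the support of $\chi_L$, the boundary geodesics bound long annuli, so their lengths tend to zero. By the collar lemma, the $g_e$ extend to discs whose radii tend to infinity.

Proposition \ref{P:line}(iv) therefore applies uniformly on the support of $\phi\chi_L$. The plumbing coordinates $(S',Y',q)$ of $X$ satisfy
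\[
S'-S\to0,\qquad Y'-Y\to0,\qquad\log q_e-\log f_e'(0)-\log g_e'(0)\to0.
\]
The hull lies in the part of $X$ which comes from $S'$. The spheres $S$ and $S'$ share a neighbourhood of $K$ containing longer and longer collars, so the two copies of $K$ are asymptotically equal. The same estimates hold if we start from $(S',K,Y',L+\log q)$ in a compact set, because the face then has short boundary geodesics, $Y-Y'\to0$, and $g_e'(0)$ is comparable to $|q_e|$. On these sets, locality and Proposition \ref{P:line}(iv) give
\[
\M_0=(1+o(1))\,|\omega_S|^2(\d S')\,\P_{S'}(\d K)\,|\omega_Y|^2(\d Y')\prod_e\Big|\frac{\d q_e}{q_e}\Big|^2.
\]
It follows that
\[
\Q'(\phi)\,\varrho(\chi_L)\longrightarrow\Q(\phi)\int\chi\,|\omega_Y|^2\,\d y.
\]
So $\Q'$ is a multiple of $\Q$, with a constant which depends only on $\varrho$. We absorb it into $\varrho$.
\end{proof}

\section{The recursion: proof of Theorem \ref{T:main}}

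\subsection{Orthogonality on the sphere}

Let $u_h$ be the normalised form on $S$ with weights $h_e>1$ at the new punctures, and the given weights at the others. It is $\omega_S$ times a monomial in the tangent vectors and the $f_e'(0)$. On a twice-punctured sphere, it exists only when the two weights agree. We identify sections with functions by means of $\omega_S$, and restrict $\Q$ to one period of each angle. By definition,
\begin{equation}\label{E:V}
\mathsf V(h):=\frac1{(2\pi)^r}\int|u_h|^2\,\d\Q
\end{equation}
equals $\sB(\Delta_1,\Delta_j;h)$ or $\sC(\Delta_1;h_1,h_2)$ for the measures of Lemma \ref{L:McShane}. For discs with the measure $\prod\nu_{h_e}$, it equals $\prod_e(\st(h_e)/2\pi)$. We consider only these three cases.

\begin{lemma}\label{L:orth}
For $h-h'\in\Z^r$, we have in $L^2(\Q)$
\[
\langle L_{-\bk}u_h,L_{-\bk'}u_{h'}\rangle=(2\pi)^r\,\ind_{\{h=h'\}}\,G_h(\bk,\bk')\,\mathsf V(h).
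\]
\end{lemma}

\begin{proof}
For linear charts, $L_{-\bk}u_h/u_h$ is a constant times $\prod f_e'(0)^{|\bk_e|}$. A general chart differs from a linear one by an exponential of the $L_n$, $n>0$. So this ratio is a polynomial in the $f_e'(0)$ and the $f_e^{(m)}(0)/f_e'(0)$. These are bounded on the support of $\Q$ by Koebe's estimates. Hence all descendants lie in $L^2(\Q)$.

Fix $e$, $n\ge1$ and $\zeta\in\C$. The field $\xi=(\bar\zeta z^{1-n}-\zeta z^{1+n})\partial_z$ is tangent to the unit circle. After regluing by its flow inside $f_e(\D)$, the new chart still uniformises the face. Thus $\hat\xi$ defines a real vector field on $\cS$.

Add tangent vectors at the new punctures, pointing in the directions $f_e'(0)$. The faces are now discs without automorphisms, with one real modulus each. The measure $\M$ for the surface $S$ is the product of $\Q$ with Lebesgue measure in these moduli. Represent $\hat\xi$ by $\mu=\bar\partial(\chi\xi)$, where $\chi$ is a radial cutoff. Lemma \ref{L:ibp} and Proposition \ref{P:line}(ii) show that the divergence of $\hat\xi$ for $\Q$ is
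\[
2\,\mathrm{Re}(L_\xi\omega_S/\omega_S)+j_\xi
\]
for some constant $j_\xi$. Rotating the chart by $\pi/n$ preserves $\Q$ and changes $\xi$ into $-\xi$. So $j_\xi=0$.

Apply this to $u\overline{u'}$, where $u$ and $u'$ are descendants of $u_h$ and $u_{h'}$. This product is periodic in the angles. Cutoffs in $\log|f_e'(0)|$ and $\log|a_i|$ can be removed by dominated convergence, since these functions have bounded derivatives along $\hat\xi$. We get $\langle L_\xi u,u'\rangle+\langle u,L_\xi u'\rangle=0$. As $L_\xi=\zeta L_n-\bar\zeta L_{-n}$ and $\zeta$ is arbitrary,
\[
\langle L_nu,u'\rangle=\langle u,L_{-n}u'\rangle.
\]
Finally, $\langle u_h,u_{h'}\rangle=0$ for $h\ne h'$, by integration over the $\theta_e$. The commutation relations now give the result.
\end{proof}

\subsection{Cutting along a hull}

Let $\omega$ be a spectral component as in Lemma \ref{L:primary}, for the multicurve $\partial\Pi$. Its coefficient on $S\sqcup Y$ is $u_h\otimes\omega_h$, where $\omega_h$ is a form on $Y$. Define on $\cB$ the function
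\[
N(\omega_h)=|\omega_Y|^{-2}\sum_{\bk,\bk'}G_h^{-1}(\bk,\bk')\,\big\langle L_{-\bk}\omega_h,L_{-\bk'}\omega_h\big\rangle_H(Y,g).
\]
Each level contributes a non-negative term.

Let $\Psi\ge0$ be measurable on $\cB$, and let $\cE'$ be the part of $\cE$ corresponding to one period of the angles in $\cS$. For fixed $\Sigma$, the homogeneous components of $F$ are its Fourier modes in $\theta$, and each is a finite sum in \eqref{E:expansion}. Theorem \ref{T:factor}, Parseval's identity and Lemma \ref{L:orth} therefore give, in $[0,\infty]$,
\begin{equation}\label{E:cut}
\int_{\cE'}\Psi\,\|\omega\|^2\,\d\P=(2\pi)^r\sum_h\mathsf V(h)\int_\cB\Psi\,N(\omega_h)\,\d\varrho.
\end{equation}

To eliminate $\varrho$, apply \eqref{E:cut} a second time, to the form $\omega_h$ on surfaces of the type of $Y$. Take as hull the discs around the $r$ new punctures, with the measure $\prod\nu_{h_e}$. The faces range over the same space $\cB$. In this expansion only the weight $h$ occurs, since $S$ consists of twice-punctured spheres. Its coefficient is $\omega_h$ itself, by Proposition \ref{P:line}(iv). Thus
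\[
\int\Psi\,\|\omega_h\|^2\prod_e\d\nu_{h_e}=\prod_e\st(h_e)\int_\cB\Psi\,N(\omega_h)\,\d\varrho.
\]
The measure $\varrho$ is the same in both formulas, so
\begin{equation}\label{E:compare}
\int_{\cE'}\Psi\,\|\omega\|^2\,\d\P=(2\pi)^r\sum_h\frac{\mathsf V(h)}{\prod_e\st(h_e)}\int\Psi\,\|\omega_h\|^2\prod_e\d\nu_{h_e}.
\end{equation}

\subsection{Proof of Theorem \ref{T:main}}

The case $(0,3)$ is the definition of $\sA$.

Suppose that $(g,n)\ne(0,3),(1,1)$. Every face in \eqref{E:McShane} then has components of negative Euler characteristic. Insert \eqref{E:McShane} into \eqref{E:amplitude}. When $r=2$, order the two boundary curves, at the cost of a factor $\frac12$. As in \cite{Mir07}, each orbit of pants unfolds to an integral over Teichm\"uller space modulo the stabiliser. The stabiliser is an extension of the mapping class group of the face by the twists supported in $\Pi$. So the unfolded integral is the left side of \eqref{E:compare} with $\Psi=\Psi_0\chi$, where the translates of $\chi\ge0$ under the mapping class group of the face sum to one. For this $\Psi$, the last integral in \eqref{E:compare} is $\cZ(\omega_h)$. Integrating against $\rho(\d\tau)$ and using the values of \eqref{E:V}, we obtain \eqref{E:recursion}.

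For $(g,n)=(1,1)$ the face is an annulus, so we add an auxiliary puncture $y$ of weight $0$. Let $\omega'=\omega\wedge\d y$. Let $\Psi(\Sigma,y)$ be the density at $y$ of the uniform probability measure for the flat metric of the annulus. Since $\Psi$ integrates to one, unfolding shows that $2\cZ(\omega)$ is the left side of \eqref{E:compare} for $\omega'$, integrated over $\tau$.

The form $\omega'$ is killed by $L_{-1}$ at $y$, and so are its coefficients $\omega'_{h,h'}$. These are forms on the three-punctured sphere, so they vanish unless $h=h'$. Cutting one curve at a time shows that $\omega'_{h,h}=\pm\omega_h$.

It remains to integrate $\Psi$, evaluated at $y=1$, over pairs of nested loops around $0$ with weight $(\CR_0(\eta)\CR_\infty(\eta'))^{2h-2}$. This weighted measure is $\C^*$-invariant. The integral is therefore its mass per unit of the Haar measure $|\d y/y|^2$. Integrating first the inner loop and then the outer one, we find $\sm(h)\st(h)/2\pi$. Substituting in \eqref{E:compare} gives \eqref{E:torus}.\qed

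\section{The vertices: proof of Theorem \ref{T:vertices}}\label{S:vertices}

\subsection{Inputs from Liouville quantum gravity}

Let $\gamma=2b=\sqrt{8/3}$, and let $A$ be quantum area multiplied by $\sin(\pi b^2)$. We write $\QD_{i,j}(\ell)$ for the quantum disc of boundary length $\ell$ with $i$ bulk and $j$ boundary marked points. The masses of $\QD_{0,1}$, $\QD_{1,0}$ and $\QD_{1,1}$ are proportional to $\ell^{-5/2}$, $\ell^{-3/2}$ and $\ell^{-1/2}$. Below, $\propto$ means equality up to an absolute constant. We use the following results.

\begin{enumerate}[label=(Q\arabic*),leftmargin=*]
\item A quantum sphere cut along an independent $\nu$-loop is a uniform welding of two discs, with law $\propto\int\QD(\ell)\otimes\QD(\ell)\,\ell\,\d\ell$ \cite{AHS23}. With three marked points, the sphere is the Liouville field with three $\gamma$-insertions \cite{AHS17}.

\item Run radial SLE$_6$ on $\QD_{1,1}(\ell)$, in quantum natural time. The boundary length $L_t$ of the unexplored region is a $3/2$-stable process with downward jumps of intensity $y^{-5/2}\d y$, killed below $0$ and weighted by $(L_t/\ell)^{-1/2}$. Given this process, the swallowed regions and the unexplored region are independent discs of types $\QD_{0,1}$ and $\QD_{1,1}$. For whole-plane SLE$_6$ on the doubly marked sphere, $L$ is a reversed stable excursion, with the same transitions and with occupation measure $\propto\ell^{-1/2}\d\ell$ \cite{MS19}.

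\item Run whole-plane SLE$_6$ from the marked point of $\QD_{1,0}(\ell')$ until it hits the boundary. The complement of the hull has law $\propto\int_0^\infty\QD_{0,1}(\ell+\ell')\,\d\ell$. This follows from \cite[Theorem 3.1]{CFSX} and \cite[Theorem 9.1]{LSW03}. They give the statement with a power of $\ell$ as density, and the total mass $\ell'^{-3/2}$ forces the exponent to be zero.

\item Let $\alpha=Q-bp$ with $0<p\le\frac12$. For the Liouville field on $\D$ with an $\alpha$-insertion at $0$, weighted by $e^{-A}$, the boundary length has density $\propto n(p)K_p(\ell)/\ell$ \cite{Rem20,ARS21}. Here $K_p$ is the Bessel function, and
\[
n(p)=\big(\pi/\Gamma(\tfrac13)\big)^p\,\Gamma(1-\tfrac23p)/\Gamma(p).
\]
Under $\QD_{0,1}(\ell)$, the mean of $e^{-A}$ is $(1+\ell)e^{-\ell}$.

\item For the Liouville field on the sphere with insertions $\alpha_i=Q-bp_i$ at $0,1,\infty$, the integral of $e^{-A}$ is $\propto n(p_1)n(p_2)n(p_3)/R$. This is the DOZZ formula \cite{KRV20} at cosmological constant $\sin(\pi b^2)$.
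\end{enumerate}

\subsection{The law of the three discs}

Place the configurations of Section \ref{SS:main} on an independent quantum sphere with three marked points, with $\eta_1$ sampled from $\nu$. We compute the joint law of the pointed quantum surfaces $D_1,D_2,D_3$, weighted by $e^{-A}$ of their complement. By (Q1), the disc $D_1$ and its exterior, marked at $z_3$, have law $\propto\int\QD_{1,0}(\ell_1)\otimes\QD_{1,1}(\ell_1)\,\d\ell_1$.

Weight each jump $y$ of the stable process by $(1+y)e^{-y}$. This gives a killed L\'evy process with Laplace exponent
\[
\psi(\lambda)=\Gamma(-\tfrac32)(1+\lambda)^{3/2}+\Gamma(-\tfrac12)(1+\lambda)^{1/2}.
\]
We have $\psi(\frac12)=0$ and $\psi(\cosh s)\propto\cosh(3s/2)$. By \cite[Theorem 8.7]{Kyp14}, its Green function $G(\ell_1,\ell)$ on $(0,\infty)$ is bounded and continuous in $\ell$, and
\begin{equation}\label{E:Green}
\int_0^\infty e^{-\lambda\ell_1}G(\ell_1,\ell)\,\d\ell_1=\frac{e^{-\ell/2}-e^{-\lambda\ell}}{\psi(\lambda)},\qquad\lambda>\tfrac12.
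\end{equation}

The exploration separates $z_2$ from $z_3$ at the jump which swallows $z_2$. By (Q2) and the compensation formula, the weighted law of $(D_2,D_3)$ at that time is
\begin{equation}\label{E:split}
\propto\iint G(\ell_1,\ell_2+\ell_3)\,\QD_{1,1}(\ell_2)\otimes\QD_{1,1}(\ell_3)\,\d\ell_2\,\d\ell_3.
\end{equation}

Now add a $\nu$-loop $\eta_2$, and restrict to the event that the exploration hits it, at a time $\sigma$. We claim that the weighted law is
\begin{equation}\label{E:hit}
\propto\iint G(\ell_1,\ell)\,\QD_{1,1}(\ell_2)\otimes\QD_{1,1}(\ell+\ell_2)\,\d\ell_2\,\d\ell.
\end{equation}
Let $H^\delta_\ell$ be the law of $(D_2,D_3)$ on $\{\sigma\le\delta\}$, for an exploration started on the boundary of $\QD_{1,1}(\ell)$. Restrict the boundary lengths of $D_2$ and $D_3$ to a compact set. Nothing is swallowed at time $\sigma$, so $L$ and the swallowed area are continuous there. Insert $\delta^{-1}\int_0^\infty\ind_{\{t<\sigma\le t+\delta\}}\d t$, which increases to $1$ as $\delta\downarrow0$. Apply (Q2) and the restriction property of $\nu$ at time $t$. The law we want is then
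\[
\lim_{\delta\to0}\ \delta^{-1}\int G(\ell_1,\ell)\,H_\ell^\delta\,\d\ell.
\]
Repeat the argument for whole-plane SLE$_6$ from $z_1$, without the area weight. It shows that $\delta^{-1}H^\delta_\ell\,\d\ell$ converges, jointly in $\ell$, to a multiple of the law of $(L_\sigma,D_2,D_3)$ in that setting. Cutting first along $\eta_2$ by (Q1), and then using (Q3), identifies this law as $\propto\QD_{1,1}(\ell_2)\otimes\QD_{1,1}(\ell+\ell_2)\,\d\ell_2\,\d\ell$. The Green functions with and without the area weight are bounded and continuous in $\ell$. This justifies the limits and proves \eqref{E:hit}.

\subsection{Proof of Theorem \ref{T:vertices}}

We have $\sB=\sC$ for $h_2=1$ by definition. For $h_2>1$, write $\sB=\sm(h_2)\,\sC+\sB^{\rm hit}$, according to whether the exploration swallows or hits $\eta_2$.

Suppose first that $0<p_i<\frac12$. Let $\phi$ be the field on the sphere, and let $f_i:\D\to D_i$ be uniformising maps centred at $z_i$, with uniform rotations. Set $\phi_i=\phi\circ f_i+Q\log|f_i'|$. As in \cite{ACSWb}, weight both descriptions of the three discs by
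\[
\prod_i\varepsilon^{(\alpha_i^2-\gamma^2)/2}e^{(\alpha_i-\gamma)\phi_{i,\varepsilon}(0)},
\]
where $\phi_{i,\varepsilon}$ is the circle average, and let $\varepsilon\to0$. By Girsanov's theorem, each $\gamma$-insertion becomes an $\alpha_i$-insertion. On the sphere, we also gain the factor $\prod|f_i'(0)|^{2h_i-2}$. Now integrate $e^{-A}$, using (Q4) and (Q5). The factors $n(p_i)$ cancel, and both $\sC$ and $\sB^{\rm hit}$ take the form
\[
\text{const}\cdot R\iint\frac{K_{p_1}(\ell_1)}{\ell_1}\,G(\ell_1,\ell)\,E(\ell)\,\d\ell\,\d\ell_1.
\]
By \eqref{E:split} and \eqref{E:hit}, the functions $E$ are respectively
\[
\int_0^\ell K_{p_2}(y)K_{p_3}(\ell-y)\,\d y\qquad\text{and}\qquad\int_0^\infty K_{p_2}(y)K_{p_3}(\ell+y)\,\d y.
\]
Since $k_p$ is the Laplace transform of $K_p$, their Laplace transforms are $k_{p_2}k_{p_3}$ and $k_{p_2,p_3}$. Combining \eqref{E:Green} with
\[
\frac{K_p(\ell)}{\ell}=\frac1p\int_0^\infty e^{-\ell\cosh s}\sinh ps\,\sinh s\,\d s,
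\]
we find
\[
\sC=c\,R\,\cI_{h_1}[k_{p_2}k_{p_3}],\qquad\sB^{\rm hit}=c'R\,\cI_{h_1}[k_{p_2,p_3}],
\]
for absolute constants $c$ and $c'$.

The left sides are Laplace transforms, so they are analytic for $h_i>1$. The right sides are analytic in each $p_i$, and even by the shift relations of $\Upsilon$. The identities therefore extend to all $h_i>1$. They extend by continuity to weight $1$ for the domains $D_2$ and $D_3$ cut out by the exploration. For $h_1=1$, multiply by $2h_1-2$ and let $h_1\downarrow1$. The measure of $\eta_1$ becomes a unit mass on vanishing loops, the exploration converges to whole-plane SLE$_6$, and $(2h_1-2)\cI_{h_1}\to\cI_1$.

We now fix the constants. We have $k_{1/2}(\lambda)^2=\pi^2/(2+2\lambda)$, and elementary integrals give
\[
\cI_1[k_{1/2}^2]=1,\qquad\cI_h[k_{1/2}^2]=\sm(h)\quad(h>1),
\]
\[
\cI_1[k_pk_{1/2}]=\frac{2\sin(\pi p/3)}{\sin\pi p},\qquad\cI_1[k_{p,1/2}]=\frac{\tan(\pi p/3)}{\sin\pi p}.
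\]
Since $\sC(1;1,1)=1$, we get $c=1$. Both $\sB(1,h;1)$ and $\sC(h;1,1)$ are the mass of a single loop. Equating them gives $c'=3\pi$.

For $\sA$, let $h_2,h_3>1$. The exploration hits $\eta_2$, hits $\eta_3$, or separates them. Summing over the three cases and using \eqref{E:tm},
\[
\sA=\sm(h_2)\sm(h_3)\,R\;\cI_{h_1}\big[\cos(\pi p_2)\,k_{p_2,p_3}+\cos(\pi p_3)\,k_{p_3,p_2}+k_{p_2}k_{p_3}\big].
\]
The function in brackets is holomorphic off $(-\infty,-1]$ and vanishes at infinity. Setting $s=t\pm i\pi$ in the definition of $k_p$ shows that the jumps of its three terms across $\lambda=-\cosh t$ cancel. At $\lambda=-1$ it is asymptotic to $\pi^2/(2+2\lambda)$. By Liouville's theorem it equals $k_{1/2}^2$, which proves the formula for $\sA$. The cases $h_2=1$ and $h_3=1$ follow on multiplying by $2h_i-2$ and letting $h_i\downarrow1$.\qed

\appendix

\section{Two checks}\label{A:checks}

These numerical comparisons are not used in the proofs. We write $p=ix$.

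\textbf{A Petersson norm.} Take $(g,n)=(1,1)$ and $\Delta_1=1$. The Virasoro block is then a character, and with its ghost factor it equals $\eta(\tau)q^{x^2/6}\d q/q$, where $\eta$ is Dedekind's function. Let $\varphi=\eta\sum_xc_xq^{x^2/6}$ be a cusp form of weight two with a unitary multiplier. The $\Upsilon$-functions cancel in \eqref{E:torus}, which becomes
\[
\int_{\mathrm{PSL}_2(\Z)\backslash\mathbb H}|\varphi|^2\,|\d\tau|^2=\sum_x\frac{6\sinh^2(\pi x/3)}{x\sinh2\pi x}\,|c_x|^2.
\]
For $\varphi=\eta^4$, Jacobi's identity gives $x=(2m+1)\sqrt3/2$ and $|c_x|=2m+1$. The right side is $0.064502+0.000193+\cdots$. The left side, computed from the periods of $y^2=x^3+1$, is approximately $0.064695$.

\textbf{The Virasoro--Shapiro amplitude.} Take $(g,n)=(0,4)$ and $\omega=(z(1-z))^{-2/3}\d z$. Then $\cZ(\omega)=\pi\Gamma(\frac13)^3/\Gamma(\frac23)^3$, which is approximately $8.11$ for each of the three channels. The first two non-zero primary coefficients are $1$ at $h=\frac43$ and approximately $-0.01408$ at $h=\frac{10}3$. They contribute approximately $7.96$ and $0.15$ to \eqref{E:recursion}.

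\end{document}
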